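\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}{Corollary}[athm]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bA}{\mathbf{A}}
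\newcommand{\one}{\mathbf{1}}
\newcommand{\Ei}{\mathbf{E}_\infty}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GrCob}{\mathrm{GrCob}}
\newcommand{\CellCob}{\mathrm{CellCob}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\bCob}{\mathbb{C}\mathrm{ob}}
\newcommand{\Cospan}{\mathrm{Cospan}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Psh}{\mathrm{Psh}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\CMon}{\mathrm{CMon}}
\newcommand{\cat}{\mathrm{Cat}_\infty}
\newcommand{\PrL}{\mathrm{Pr}^L}
\newcommand{\Frob}{\mathrm{Frob}^{\mathrm{ext}}}
\newcommand{\map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ND}{\mathrm{ND}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Un}{\mathrm{Un}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
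\newcommand{\nd}{\mathrm{nd}}
\newcommand{\ot}{\leftarrow}
\DeclareMathOperator*{\colim}{colim}

\title{Universal property of cell cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bianchi and Zhang characterised the $\infty$-category $\GrCob$ of graph cobordisms as the initial $\Ei$-Frobenius algebra with factorization homology. We extend their theorem from graphs to cell complexes of any dimension $n\le\infty$. For $n=\infty$ we determine the universal object: its morphisms are cospans of spaces with a trivialisation of their Euler characteristic in Waldhausen's smooth Whitehead spectrum. In particular, the natural units of the factorization homology over a manifold form its stable $h$-cobordism space. We also prove, for every $n$, an $(\infty,2)$-categorical universal property which assumes no colimits and from which every field theory arises. For $\GrCob$ it covers the string topology of manifolds with arbitrary fundamental group.
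\end{abstract}
\maketitle

\section{Introduction}
A graph cobordism from a space $X$ to a space $Y$ is a cospan $X\to W\ot Y$ in which $W$ is built from $Y$ by attaching finitely many cells of dimension at most one. Bianchi \cite{Bia2} organised graph cobordisms into a symmetric monoidal $\infty$-category $\GrCob$ that parametrises string topology operations. By a theorem of Barkan--Steinebrunner, its full subcategory $\Gr$ on finite sets is freely generated by an $\Ei$-Frobenius algebra. This is an $\Ei$-algebra $\cA$ with a map $\lambda\colon\cA\to\one$ whose composite with the multiplication is a perfect pairing. Bianchi and Zhang \cite[Theorem A]{BZ} then proved that $\GrCob$ arises from $\Gr$ by universally adjoining the factorization homologies of this algebra.

Their theorem is restricted in two ways. It only sees cells of dimension at most one, and it only describes field theories whose values are given by colimits. As they point out, the second restriction leaves out the string topology of manifolds that are not simply connected. In this article we remove both restrictions. We need two definitions.

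\begin{definition}\label{def:nFrob}
Let $\cA$ be an $\Ei$-algebra in a symmetric monoidal $\infty$-category $\V$. As in \cite{BZ}, we call $\cA$ \emph{extendable} if for every space $X$ the colimit
\[\int_X\cA:=\colim_{I\in\Fin_{/X}}\cA^{\otimes I}\]
exists and is preserved by all functors $-\otimes v$. Extendable $\Ei$-Frobenius algebras $(\V,\cA)$ form an $\infty$-category $\Frob$. Its morphisms are the symmetric monoidal functors under $\Gr$ that preserve the colimits $\int_X\cA$.

Let $\widehat\V$ be the free cocompletion of $\V$ that preserves the colimits $(\int_X\cA)\otimes v$. For $1\le n\le\infty$, we say that $(\V,\cA)\in\Frob$ is \emph{$n$-Frobenius} if $\cA$ is dualizable in $\Mod_{\int_{S^k}\cA}(\widehat\V)$ for all $0\le k<n-1$.
\end{definition}

If $\V$ is presentably symmetric monoidal, one may use $\V$ in place of $\widehat\V$; see Lemma \ref{lem:algebra}. The condition is empty for $n=1$, and for $n=2$ it says that $\cA$ is smooth. The same dualizability conditions appear in Lurie's discussion of fully dualizable $\mathbf E_n$-algebras \cite[\S4.1]{Lur}.

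One might guess that the universal $\infty$-Frobenius algebra lives in the category of all cospans $X\to W\ot Y$ with $W$ finite relative to $Y$. This guess is wrong, and algebraic $K$-theory measures the error. Let $\bA(W)$ be Waldhausen's $K$-theory spectrum of $W$, and let $\Wh(W)$ be the smooth Whitehead spectrum, the cofibre of $\Sigma^\infty_+W\to\bA(W)$. A relatively finite map $f\colon Y\to W$ has an Euler characteristic $\chi(f)\in\Omega^\infty\bA(W)$.

\begin{definition}\label{def:informal}
A \emph{cell cobordism} from $X$ to $Y$ is a cospan $X\to W\xleftarrow{f}Y$ with $f$ relatively finite, together with a nullhomotopy of the image of $\chi(f)$ in $\Omega^\infty\Wh(W)$. Cell cobordisms are the morphisms of a symmetric monoidal $\infty$-category $\CellCob$, which we construct in Definition \ref{def:CellCob}.
\end{definition}

\begin{athm}\label{thm:A}
There is a sequence $\Cob_1\to\Cob_2\to\dots\to\Cob_\infty$ in $\Frob$, lying over $\Cospan(\Ss)$, with the following properties.
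\begin{enumerate}
\item $\Cob_1\simeq\GrCob$ and $\Cob_\infty\simeq\CellCob$.
\item The objects of $\Cob_n$ are spaces. A cospan $X\to W\ot Y$ lifts to $\Cob_n$ if and only if $W$ can be built from $Y$ with finitely many cells of dimension at most $n$.
\item For $(\V,\cA)\in\Frob$, the space of morphisms $\Cob_n\to(\V,\cA)$ is contractible if $\cA$ is $n$-Frobenius, and empty otherwise.
\end{enumerate}
In particular $\Cob_n$ is the initial extendable $n$-Frobenius algebra, and $\CellCob$ is the initial extendable $\infty$-Frobenius algebra.
\end{athm}

The case $n=1$ is \cite[Theorem A]{BZ}. The proof there is by Kan extension from finite sets, and rests on the fact that the attaching map of a $1$-cell factors through a finite set. This fails for $2$-cells, so we need a different argument. The case $n=\infty$ gives a purely algebraic description of the Whitehead spectrum.

\begin{acor}\label{cor:A}
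The space of operations $\int_X\cA\to\int_Y\cA$ that are natural in the extendable $\infty$-Frobenius algebra $(\V,\cA)$ is $\CellCob(X,Y)$. The space of natural units of the $\Ei$-algebra $\int_W\cA$ is $\Omega^{\infty+1}\Wh(W)$.
\end{acor}

For a compact smooth manifold $W$, the last space is the stable smooth $h$-cobordism space of $W$ \cite{WJR}. If $W$ is connected, its group of components is the Whitehead group of $\pi_1W$.

Our second theorem replaces extendability by one more categorical level. Let $\bB$ be the symmetric monoidal $(\infty,2)$-category of spaces, cospans, and maps of cospans. We construct an enlargement $\bB\to\bCob_n$ with the same objects and $1$-morphisms, whose $2$-morphisms are the cobordisms of $\Cob_n$ relative to source and target. The endomorphism category of its unit is $\Cob_n$.

\begin{athm}\label{thm:B}
Let $1\le n\le\infty$, let $\bV$ be any symmetric monoidal $(\infty,2)$-category, and let $H\colon\bB\to\bV$ be symmetric monoidal. Write $\eta\colon\one\to H(*)$ for the unit and $\varepsilon$ for its right adjoint.
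\begin{enumerate}
\item The space of symmetric monoidal extensions of $H$ to $\bCob_n$ is equivalent to the space of $2$-morphisms $\lambda\colon\varepsilon\eta\Rightarrow\id_\one$ that are $n$-nondegenerate (Definition \ref{def:ND}). For $n=1$ this is the space of counits exhibiting $\varepsilon$ as a \emph{left} adjoint of $\eta$.
\item Every symmetric monoidal functor $\Cob_n\to\V$, with arbitrary target, is obtained from such a pair $(H,\lambda)$ by passing to endomorphisms of the unit.
\end{enumerate}
The same holds with finite spaces in place of all spaces.
\end{athm}

Thus the extended category of graph cobordisms is obtained from $\bB$ by making a single adjunction two-sided. Functors $H$ are easy to produce from the universal property of cospans \cite{Mac,CLL}, or from rigid commutative algebras \cite{Neu}. Local systems on mapping spaces give the following.

\begin{acor}\label{cor:B}
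Let $R$ be an $\Ei$-ring and $M$ an $R$-oriented Poincar\'e duality space of dimension $d$, with any fundamental group. Let $\gamma\colon\Mod_R\to\V$ be symmetric monoidal, with an equivalence $\gamma(\Sigma^dR)\simeq\one$. Then $X\mapsto\gamma(R\otimes\Sigma^\infty_+M^X)$ extends to a symmetric monoidal functor $\GrCob^\op\to\V$ sending $\lambda$ to the fundamental class.
\end{acor}

One may take for $\gamma$ the quotient by the Picard groupoid considered in \cite{BZ}. Field theories of this kind were first constructed by Bianchi \cite{Bia2}. The point here is that they now follow from a universal property; we do not compare the two constructions.

\begin{remark}
The results of \cite{BZ} are modelled on those of Barkan--Steinebrunner--Zhang for open-closed cobordisms \cite{BSZ}. A different $(\infty,2)$-category of graphs, with finite sets as objects and graph cobordisms as $1$-morphisms, is presented by generators and relations in \cite{Bia1}.

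We define $\Cob_n$ by one generator for each cell and one relation for each cancellation. This is inspired by Lurie's index filtration \cite[\S3.4]{Lur}. The closest precedent for the case $n=\infty$ is unpublished work of Igusa--Waldhausen, which models $\Omega^\infty\Sigma^\infty_+W$ by cell complexes and elementary expansions; see \cite[\S4]{Ohr} for an account. Lifts of $\chi$ to stable homotopy are familiar from Dwyer--Weiss--Williams \cite{DWW}. We use neither result. The relation between cospans and $K$-theory is due to Raptis--Steimle \cite{RS1,RS2}.

The trace theories of Section \ref{sec:traces} are a coherent form of the bivariant theories of Fulton--MacPherson \cite{FM}. Their nondegeneracy criterion follows the pattern of ambidexterity \cite{HL} and of Poincar\'e duality in six-functor formalisms \cite{Sch}. Proposition \ref{prop:principal} was suggested by the deformation theory of $\infty$-categories in \cite{HNP}.
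\end{remark}

\begin{remark}
For $2\le n<\infty$ we obtain a presentation of $\Cob_n$ and both universal properties, but no closed formula for its morphism spaces. For $n=2$ the relations are of Andrews--Curtis type, and we do not expect a formula in terms of $K$-theory.
\end{remark}

\section{Recollections}
From now on we say category for $\infty$-category. We enlarge the universe whenever we form presheaves on a large category. Throughout, $\C$ is either $\Ss$ or its full subcategory of finite spaces. We write $\B=\Cospan(\C)$, with the disjoint union as monoidal product, and $\bB$ for the corresponding $(\infty,2)$-category.

A map $u$ in $\C$ gives a \emph{forward} morphism $u$ of $\B$, and a map $f\colon Y\to W$ gives a \emph{backward} morphism $\bar f\colon W\to Y$. The cospan $X\xrightarrow{u}W\xleftarrow{f}Y$ is the composite $\bar fu$, and the two classes form an orthogonal factorization system \cite[\S4]{HHLN}. Given $g\colon Y\to Y'$, we write $f'\colon Y'\to W'$ and $g'\colon W\to W'$ for the other two sides of the pushout square. Then
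\begin{equation}\label{eq:exchange}
g\circ\bar f\simeq\overline{f'}\circ g'.
\end{equation}

For $k\ge0$ let $c_k\colon S^{k-1}\to*$ be the collapse map, where $S^{-1}=\emptyset$. The codiagonal of $c_k$ is $c_{k+1}$. A map is \emph{relatively finite} if it is a finite composite of cobase changes of the maps $c_k$. By induction on cells, the codiagonal $\nabla\colon W\sqcup_YW\to W$ of a relatively finite map $f\colon Y\to W$ is relatively finite. If $f$ and $gf$ are relatively finite then so is $g\colon W\to Z$, because it factors as $W\to W\sqcup_YZ\to Z$ through cobase changes of $gf$ and $\nabla$.

We let $\bA(W)$ be the $K$-theory spectrum of relatively finite retractive spaces over $W$ \cite{Wal}, so that $\pi_0\bA(W)=\mathbb Z[\pi_0W]$. The class $\chi(f)$ is that of the retractive space $W\sqcup_YW$. The natural map $\Sigma^\infty_+W\to\bA(W)$ is determined by $\chi(c_0)=[S^0]$, and its cofibre $\Wh(W)$ is connected.

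We use the following facts about graph cobordisms.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \textup{(Barkan--Steinebrunner; see \cite[Theorem 2.3]{BZ} and \cite{Bia1}.)} Symmetric monoidal functors $\Gr\to\V$ that extend a given $\Ei$-algebra $\Fin\to\V$ correspond to Frobenius forms $\lambda$ on it.
\item \textup{\cite[7.9--7.12]{Bia2}} There are symmetric monoidal functors $\Ss\to\GrCob\to\Cospan(\Ss)$, the first essentially surjective, whose composite is the forward inclusion. The full subcategory on finite sets is $\Gr$. The second functor identifies the fibre of $\GrCob(X,Y)\to\GrCob(\emptyset,Y)$ over a morphism with cospan $\emptyset\to W\ot Y$ with $\map(X,W)$.
\item \textup{\cite[Corollary 3.8]{BZ}} The functor $\Fin_{/X}\to\Gr\times_{\GrCob}\GrCob_{/X}$ is final for every space $X$.
\end{enumerate}
\end{theorem}

A lax symmetric monoidal functor $G$ is an \emph{operadic left Kan extension} from a full symmetric monoidal subcategory if every $G\otimes v$ is a pointwise left Kan extension. Restriction identifies such functors with the lax symmetric monoidal functors whose pointwise Kan extension exists and is preserved by every $-\otimes v$; see \cite[\S3.1.3]{HA} and \cite[Theorem 7.6]{BSZ}.

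Finally, we need the first step of Lurie's unfolding \cite[\S3.3]{Lur}, in the form given in \cite[\S2]{HN}; see also \cite{Hei}. It applies because every object of $\B$ is self-dual.

\begin{theorem}\label{thm:unfold}
The assignment $(H\colon\B\to\bV)\mapsto D:=\bV(\one,H(-))$ is an equivalence between essentially surjective symmetric monoidal functors from $\B$ to symmetric monoidal $(\infty,2)$-categories, and lax symmetric monoidal functors $\B\to\cat$. Moreover $\bV(HS,HT)\simeq D(S\sqcup T)$.
\end{theorem}

\section{Trace theories and the categories \texorpdfstring{$\Cob_n$}{Cob n}}\label{sec:traces}
In this section we study categories of cospans whose backward leg carries extra structure. We define $\Cob_n$ as a universal such category, and we identify $\Cob_1$.

\subsection{Nondegenerate traces}
\begin{definition}
A \emph{trace theory} is a factorization $\C\xrightarrow{j}\T\xrightarrow{p}\B$ of the forward inclusion through symmetric monoidal functors, such that $j$ sends every morphism to a $p$-cocartesian one. It is \emph{reduced} if $j$ is essentially surjective. Trace theories form a full subcategory of $\CAlg(\cat)_{\C//\B}$.

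For $f\colon Y\to W$, the space $\Tr(f)$ of \emph{traces} on $f$ is the fibre of $\T(jW,jY)\to\B(W,Y)$ over $\bar f$.
\end{definition}

The functor $j$ is determined by $p$. Indeed, the cocartesian lifts of the forward morphisms $\emptyset\to X$ span a full subcategory of $\T_{\one/}$. It maps fully faithfully to the full subcategory of $\B_{\emptyset/}$ on the forward morphisms, which is $\C$. So $j$ exists exactly when these lifts exist and are closed under $\otimes$, and it is then unique. Likewise, a morphism of trace theories is just a symmetric monoidal functor over $\B$ that preserves these lifts.

Since $j(u)$ is cocartesian, the space of morphisms $jX\to jY$ over $\bar fu$ is $\Tr(f)$. Also, if $w\colon\one\to jY$ lies over $\emptyset\to W\ot Y$, then
\begin{equation}\label{eq:fibre}
\fib_w\big(\T(jX,jY)\to\T(\one,jY)\big)\simeq\map(X,W).
\end{equation}
Hence, if $\T$ is reduced, $j$ preserves those colimits of spaces that have weakly contractible shape. In particular
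\begin{equation}\label{eq:extendable}
\colim_{I\in\Fin_{/X}}jI\otimes jY\simeq jX\otimes jY .
\end{equation}

Composition in $\T$ gives maps $\Tr(f)\times\Tr(h)\to\Tr(hf)$, which we write $(\tau,\sigma)\mapsto\tau\circ\sigma$. By \eqref{eq:exchange} there is also a \emph{cobase change} map $g_*\colon\Tr(f)\to\Tr(f')$, characterised by $j(g)\circ\tau\simeq g_*\tau\circ j(g')$. It is functorial in $g$ and satisfies $g_*(\tau\circ\sigma)\simeq g_*\tau\circ g'_*\sigma$.

Tensoring with $j(\emptyset\to Z)$ shows that $\tau\otimes\id_{jZ}$ is the cobase change of $\tau$ along $Y\to Y\sqcup Z$. Now let $\tau\in\Tr(f)$ and $\sigma\in\Tr(g)$, where $f$ and $g$ both have source $Y$. Computing the cobase change of $\tau\otimes\sigma$ along the fold map $Y\sqcup Y\to Y$ in two ways gives
\begin{equation}\label{eq:comm}
\tau\circ f_*\sigma\simeq\sigma\circ g_*\tau ,
\end{equation}
naturally in $\tau$ and $\sigma$.

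We call $\tau\in\Tr(f)$ \emph{cartesian} if $\tau\circ-\colon\Tr(g)\to\Tr(gf)$ is an equivalence for every $g\colon W\to Z$. We call it \emph{nondegenerate} if all its cobase changes are cartesian. Nondegenerate traces are closed under composition and cobase change, hence under $\otimes$. Let $i_1,i_2\colon W\to W\sqcup_YW$ be the two inclusions, and let $\tau_1\in\Tr(i_1)$ and $\tau_2\in\Tr(i_2)$ be the two cobase changes of $\tau$ along $f$.

\begin{lemma}\label{lem:nondeg}
\leavevmode
\begin{enumerate}
\item A trace $\tau$ is nondegenerate if and only if there is $\delta\in\Tr(\nabla)$ with $\tau_1\circ\delta\simeq\id$. In particular, morphisms of trace theories preserve nondegeneracy.
\item In this case $\delta$, together with the homotopy, is unique up to contractible choice. It is cartesian and satisfies $\tau_2\circ\delta\simeq\id$. We denote it by $\tau^\dagger$.
\item If $f$ carries a nondegenerate trace, then every cartesian trace on $f$ is nondegenerate.
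\end{enumerate}
\end{lemma}
\begin{proof}
If $\tau$ is nondegenerate, then $\tau_1\circ-\colon\Tr(\nabla)\to\Tr(\id_W)$ is an equivalence. This gives the existence and uniqueness of $\delta$, and $\delta$ is cartesian by two-out-of-three.

Conversely, the existence of $\delta$ is stable under cobase change, so it suffices to deduce from it that $\tau$ is cartesian. Fix $g\colon W\to Z$ and let $e=\id\sqcup g\colon W\sqcup_YW\to W\sqcup_YZ$. For any $\delta\in\Tr(\nabla)$, define
\[\kappa_\delta\colon\Tr(gf)\to\Tr(g),\qquad\kappa_\delta(\rho)=f_*\rho\circ e_*\delta .\]
Applying \eqref{eq:comm} once in each line, and using $\nabla i_2=\id$, we find
\begin{align*}
\kappa_\delta(\tau\circ\sigma)&\simeq\tau_1\circ(i_2)_*\sigma\circ e_*\delta\simeq(\tau_1\circ\delta)\circ\sigma,\\
\tau\circ\kappa_\delta(\rho)&\simeq\rho\circ(gf)_*\tau\circ e_*\delta\simeq\rho\circ g_*(\tau_2\circ\delta).
\end{align*}
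If $\tau_1\circ\delta\simeq\id$, then $\kappa_\delta$ is a left inverse of $\tau\circ-$. Flipping the two copies of $W$ turns $\delta$ into a trace $\delta'$ with $\tau_2\circ\delta'\simeq\id$, and $\kappa_{\delta'}$ is a right inverse. So $\tau$ is cartesian. The second line with $g=\id$ and $\rho=\tau$ now reads $\tau\simeq\tau\circ(\tau_2\circ\delta)$, whence $\tau_2\circ\delta\simeq\id$.

For (3), let $\tau$ be nondegenerate and $\sigma$ cartesian. Then $\sigma\simeq\tau\circ v$ for some $v\in\Tr(\id_W)$. The trace $v$ is cartesian by two-out-of-three, hence invertible, hence nondegenerate.
\end{proof}

\subsection{Generators and relations}
\begin{definition}\label{def:ND}
Given $\lambda\in\Tr(c_0)$, put $\delta_0=\lambda$, and put $\delta_{k+1}=\delta_k^\dagger\in\Tr(c_{k+1})$ as long as $\delta_k$ is nondegenerate. We call $\lambda$ \emph{$n$-nondegenerate} if $\delta_k$ is defined and nondegenerate for all $k<n$. Such traces form a union of components $\ND_n(\T)\subseteq\Tr(c_0)$.
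\end{definition}

\begin{proposition}\label{prop:exist}
For $1\le n\le\infty$, the functor $\ND_n$ is corepresented by a reduced trace theory $\Cob_n$. A map $f$ carries a trace in $\Cob_n$ if and only if it is a finite composite of cobase changes of maps $c_k$ with $k\le n$.
\end{proposition}
\begin{proof}
That $j(u)$ is cocartesian is a unique lifting condition for horns $\Lambda^2_0\subset\Delta^2$. So trace theories form an accessible localisation of $\CAlg(\cat)_{\C//\B}$, and in particular a presentable category. Each functor $\T\mapsto\Tr(f)$ is corepresented by freely adjoining a morphism over $\bar f$ and localising.

By Lemma \ref{lem:nondeg}, $\ND_n(\T)$ is the space of sequences $\delta_k\in\Tr(c_k)$, $k\le n$, together with homotopies $(c_k)_*\delta_k\circ\delta_{k+1}\simeq\id$ for $k<n$. Thus $\ND_n$ is a limit of corepresentable functors, and so it is corepresentable.

Consider the subcategory of $\Cob_n$ on the objects $jX$ and on the morphisms whose backward leg is a composite as in the statement. It is a trace theory containing all the $\delta_k$ and the homotopies. The identity of $\Cob_n$ therefore factors through it, so it is all of $\Cob_n$. Conversely, composites of cobase changes of the $\delta_k$ are traces on all such maps.
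\end{proof}

The inclusions $\ND_{n+1}\subseteq\ND_n$ induce the sequence $\Cob_1\to\Cob_2\to\dots\to\Cob_\infty$. In the next statement $\GrCob$ stands for its full subcategory on the objects of $\C$. The proof follows that of \cite[Theorem A]{BZ}.

\begin{proposition}\label{prop:one}
There is an equivalence of trace theories $\Cob_1\simeq\GrCob$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:known}(2), $\GrCob$ is a reduced trace theory. Let $\T$ be another one. By \eqref{eq:extendable}, $j\colon\C\to\T$ is an operadic left Kan extension from $\Fin$. By Theorem \ref{thm:known}(3), it follows that every lax symmetric monoidal functor $\GrCob\to\T$ extending $j$ is an operadic left Kan extension from $\Gr$. For the same reason, every lax symmetric monoidal functor $\Gr\to\T$ extending $j|_{\Fin}$ admits such an extension. All these functors are strong symmetric monoidal, because $j$ is. So restriction gives an equivalence
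\[\map^\otimes_{\C/}(\GrCob,\T)\simeq\map^\otimes_{\Fin/}(\Gr,\T).\]
Apply this to both $\T$ and $\B$, and use Theorem \ref{thm:known}(1). We find that morphisms of trace theories $\GrCob\to\T$ correspond to traces $\lambda\in\Tr(c_0)$ for which $\lambda\circ j(c_1)$ is a perfect pairing on $j(*)$.

A copairing for it must lie over the copairing $\emptyset\to*\ot S^0$ of $\B$. So it has the form $\delta\circ j(c_0)$ with $\delta\in\Tr(c_1)$. The two zigzag composites are $\lambda_1\circ\delta$ and $\lambda_2\circ\delta$. By Lemma \ref{lem:nondeg}, the pairing is perfect exactly when $\lambda$ is nondegenerate.
\end{proof}

\section{Cell cobordisms and the Whitehead spectrum}
In this section we construct $\CellCob$ and prove the following.

\begin{theorem}\label{thm:infty}
There is an equivalence of trace theories $\Cob_\infty\simeq\CellCob$.
\end{theorem}

The idea is as follows. If $\lambda$ is $\infty$-nondegenerate, the nondegenerate traces on a map $Y\to W$ form a torsor over the invertible traces on $\id_W$. We first classify such systems of torsors in terms of $K$-theory.

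\subsection{Principal functors}
Let $\R\subseteq\B$ be the wide subcategory of cospans whose backward leg is relatively finite.

\begin{definition}
A functor $\cP\to\R$ is \emph{principal} if both of the following hold.
\begin{itemize}
\item Forward morphisms have lifts with any given source, and all their lifts are cocartesian.
\item Backward morphisms have lifts with any given target, and all their lifts are cartesian.
\end{itemize}
\end{definition}

The fibres $Q(X)$ of a principal functor are groupoids. A map $u\colon X\to Z$ induces a cocartesian transport $u_!\colon Q(X)\to Q(Z)$. A relatively finite map $f\colon Y\to Z$ induces a cartesian transport $f_\sharp\colon Q(Y)\to Q(Z)$. The morphisms $x\to y$ over $\bar fu$ are the paths $u_!x\simeq f_\sharp y$. So a functor over $\R$ between principal categories is an equivalence as soon as it is one on fibres. Applying the same description to the composite $f_\sharp y\to y\to g_!y$, and using \eqref{eq:exchange}, we get
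\begin{equation}\label{eq:BC}
g'_!f_\sharp\simeq f'_\sharp g_! .
\end{equation}

\begin{lemma}\label{lem:theta}
Let $i\colon W\to Z$ be relatively finite, with a retraction $r$. Then $r_!i_\sharp\colon Q(W)\to Q(W)$ is an equivalence.
\end{lemma}
\begin{proof}
The map $r$ is relatively finite, since $i$ and $ri$ are. Apply \eqref{eq:BC} with $f=g=r$, and compose with $\nabla_!$ for the codiagonal $\nabla\colon W\sqcup_ZW\to W$. This gives $r_\sharp\simeq\theta r_!$, where $\theta=\nabla_!r'_\sharp$. Hence $\theta\circ r_!i_\sharp\simeq r_\sharp i_\sharp\simeq\id$.

Now $r'$ is relatively finite with retraction $\nabla$. So $\theta$ is again a map of the kind in the statement, and by what we just showed it has a left inverse too. Thus $\theta$ is an equivalence, and so is $r_!i_\sharp$.
\end{proof}

For $W\in\C$, let $\R_W$ be the category of cospans in $\C_{/W}$ with relatively finite backward leg. For any $\cP\to\R$, put $\cP_W=\cP\times_\R\R_W$, and define functors of $W$ by
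\[\Psi(\cP)(W)=|\cP_W|,\qquad b(W)=|\R_W| .\]
The spaces $b(W)$ are connected commutative monoids under disjoint union.

\begin{proposition}\label{prop:principal}
The functor $\Psi\colon(\cat)_{/\R}\to\Fun(\C,\Ss)_{/b}$ has a fully faithful right adjoint $\Theta$, whose essential image consists of the principal functors. It induces an equivalence between $\Fun(\C,\CMon)_{/b}$ and the symmetric monoidal principal functors to $\R$.
\end{proposition}

The main input is a fibre sequence.

\begin{lemma}\label{lem:B}
If $\cP\to\R$ is principal, then $Q(W)\to|\cP_W|\to|\R_W|$ is a fibre sequence over the point $\id_W$.
\end{lemma}
\begin{proof}
For $X\in\R_W$, let $\K_X=\cP_W\times_{\R_W}(\R_W)_{X/}$. Its objects are pairs
\[(X\xrightarrow{u}Z\xleftarrow{f}Y,\ y\in Q(Y)),\]
where the cospan lies over $W$. Let $\K_X^0$ be the full subcategory on the pairs whose cospan is forward. Its inclusion has the right adjoint $(\bar fu,y)\mapsto(u,f_\sharp y)$. This follows from the factorization system and the fact that $f_\sharp y\to y$ is cartesian.

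The category $\K_X^0$ is a left fibration over $\C_{X//W}$, which has the terminal object $W$. So the inclusion of the fibre is an equivalence $Q(W)\simeq|\K_X|$. Its inverse sends $(\bar fu,y)$ to $r_!f_\sharp y$, where $r\colon Z\to W$ is the structure map.

A morphism $X\to X'$ of $\R_W$ induces a functor $\K_{X'}\to\K_X$. If the morphism is forward, this induces the identity of $Q(W)$. If it is backward, given by a map $X'\to X$, it induces $r_!i_\sharp$ for the maps
\[W\xrightarrow{i}X\sqcup_{X'}W\xrightarrow{r}W .\]
This is an equivalence by Lemma \ref{lem:theta}. So Quillen's Theorem B \cite[\S4.6]{Cis} applies, and identifies the fibre with $|\K_W|\simeq Q(W)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:principal}]
A lift of a simplex of $\R$ to $\R_W$ is a map to $W$ from the apex of its total composite. Thus factorizations lift uniquely along $\R_W\to\R$, and this functor is exponentiable \cite{AF}. It follows that $\Psi$ preserves colimits, so it has a right adjoint $\Theta$.

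Write $h_X=\map(X,-)$. On an object $X\colon[0]\to\R$, and on a morphism $[1]\to\R$ given by $X\to Z\ot Y$, we have
\begin{equation}\label{eq:Psi}
\Psi[0]\simeq h_X,\qquad\Psi[1]\simeq h_X\sqcup_{h_Z}h_Y .
\end{equation}
So $\Psi$ inverts $\{0\}\subset[1]$ over any forward morphism. It also inverts $\Lambda^2_0\subset[2]$ over any simplex whose first edge is forward. Indeed, if that edge is $X\to Y$ and the second edge is $Y\to Z\ot Y'$, then both sides are sent to $h_X\sqcup_{h_Z}h_{Y'}$. The dual statements hold for backward morphisms. By adjunction, every $\Theta(E)$ is principal.

By \eqref{eq:Psi}, the fibre of $\Theta(E)$ at $W$ is the fibre of $E(W)\to b(W)$ at $\id_W$. Since $b(W)$ is connected, $\Theta$ is conservative. By Lemma \ref{lem:B}, the unit $\cP\to\Theta\Psi\cP$ is an equivalence on fibres for principal $\cP$, and hence an equivalence. The triangle identity and conservativity now show that the counit is an equivalence.

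Both slice categories are symmetric monoidal, since $\R$ and $b$ are commutative monoids. A map out of a disjoint union is a tuple of maps, so $\R_W^k\simeq\R^k\times_\R\R_W$ for all $k\ge0$. Hence $\Psi$ is symmetric monoidal. The adjunction therefore lifts to commutative algebras, with the same unit and counit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:infty}}
We next identify $b$. This is a variant of the cobordism model of Raptis--Steimle \cite{RS1,RS2}. We include a proof because the objects of $\R_W$ need not be finite.

\begin{lemma}\label{lem:Atheory}
There is an equivalence of commutative monoids $b(W)\simeq\Omega^\infty\Sigma\bA(W)$, natural in $W$. For relatively finite $f\colon Y\to W$, it takes the loop $\emptyset\to W\xrightarrow{\bar f}Y\ot\emptyset$ in $|\R_W|$ to $\chi(f)$.
\end{lemma}
\begin{proof}
Let $\mathcal N_k$ be the category of functors $[k]^\op\to\R_W$ and of transformations with forward components. For fixed $m$, the simplicial space of $m$-simplices of $\mathcal N_\bullet$ realises to the classifying space of the full subcategory of $\Fun([m],\R_W)$ on the chains of forward morphisms. In that category the constant chains are reflective. Hence $|\mathcal N_\bullet|\simeq|\R_W|$.

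The chains of backward morphisms span full subcategories $\mathcal M_k\subseteq\mathcal N_k$, forming a simplicial object. They are reflective: given a chain $x_k\to\dots\to x_0$, factor each $x_i\to x_0$ as a forward morphism followed by a backward one.

Explicitly, $\mathcal M_k$ consists of chains $Y_0\to\dots\to Y_k$ of relatively finite maps over $W$, and of transformations made of pushout squares. Cobase change along $Y_0\to W$ reflects $\mathcal M_k$ onto the groupoid of chains with $Y_0=W$. This groupoid is the $k$-th term of Waldhausen's $S_\bullet$-construction. The reflections assemble to the simplicial map $Y_\bullet\mapsto(Y_l\sqcup_{Y_i}W)_{i\le l}$, which is therefore an equivalence on realisations.

All these constructions are natural in $W$ and preserve disjoint unions. Forward morphisms become constant paths, and $\bar f$ becomes the edge $W\sqcup_YW$, which fixes our orientation convention.
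\end{proof}

Let $\cP=\Theta(E)$ for some $E\in\Fun(\C,\CMon)_{/b}$. Then $\cP\to\B$ is a trace theory, since for $u$ forward a cospan $\phi$ lies in $\R$ if and only if $\phi u$ does. All its traces are nondegenerate by Lemma \ref{lem:nondeg}(1), because lifts of backward morphisms are cartesian over $\R$ and codiagonals are relatively finite.

We can compute these traces. We have $\Psi(\C)(W)=|\C_{/W}|\simeq*$, so $j$ is adjoint to the base point of $E$. A trace on $f\colon Y\to W$ is a lift of $\bar f\colon[1]\to\R$ that agrees with $j$ on $\partial[1]$. By \eqref{eq:Psi}, the cofibre of $\Psi(\partial[1])\to\Psi[1]$ is $\Sigma(h_W)_+$. So for relatively finite $f$ we obtain
\begin{equation}\label{eq:traces}
\Tr(f)\simeq\fib_{\chi(f)}\big(\Omega E(W)\to\Omega^\infty\bA(W)\big),
\end{equation}
naturally in $E$.

\begin{definition}\label{def:CellCob}
Let $E_0(W)=\Omega^\infty\Sigma^{\infty+1}_+W$, with the map to $b(W)\simeq\Omega^\infty\Sigma\bA(W)$ determined by $\chi(c_0)$. We set $\CellCob:=\Theta(E_0)$.
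\end{definition}

The fibres $\Omega^\infty\Wh(W)$ of $\CellCob\to\R$ are connected, so this trace theory is reduced. By \eqref{eq:traces}, its morphisms are those of Definition \ref{def:informal}.

\begin{proof}[Proof of Theorem \ref{thm:infty}]
The commutative monoid $E_0(W)$ is free on the connected pointed space $\Sigma W_+$. By the Yoneda lemma, $\map(E_0,E)\simeq\Omega E(*)$ for every $E\colon\C\to\CMon$. With \eqref{eq:traces}, this gives for $E$ over $b$
\begin{equation}\label{eq:free}
\map_{/b}(E_0,E)\simeq\fib_{\chi(c_0)}\big(\Omega E(*)\to\Omega^\infty\bA(*)\big)\simeq\Tr_{\Theta(E)}(c_0).
\end{equation}
Let $\lambda$ be the trace in $\CellCob$ corresponding to the identity of $E_0$. It is $\infty$-nondegenerate, because all traces in $\CellCob$ are nondegenerate. For a trace theory $\T$, we must show that evaluation at $\lambda$ is an equivalence $\map(\CellCob,\T)\to\ND_\infty(\T)$.

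We may assume that the target is not empty. Then every $c_k$, and hence every relatively finite map, carries a nondegenerate trace in $\T$. By Lemma \ref{lem:nondeg}(2) and (3), $\ND_\infty(\T)$ is therefore the space of all nondegenerate traces on $c_0$.

Let $\T^\nd\subseteq\T$ be the subcategory on the objects $jX$ and on the morphisms over $\R$ whose trace is nondegenerate. It is a symmetric monoidal subcategory, and we claim that $\T^\nd\to\R$ is principal. A morphism over a forward $u$ is $j(u)$ followed by an invertible trace, so it is cocartesian. Lifts of $\bar f$ with a given target exist, as we just saw. Finally, let $\tau$ be a nondegenerate trace on $f$, and let $g$ be relatively finite. By Lemma \ref{lem:nondeg}(3) and two-out-of-three, the equivalence $\tau\circ-\colon\Tr(g)\to\Tr(gf)$ matches the nondegenerate traces on both sides. This says that $\tau$ is cartesian over $\R$, and proves the claim.

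By Proposition \ref{prop:principal}, $\T^\nd\simeq\Theta(E)$ for some $E$. Morphisms of trace theories preserve nondegeneracy, so every morphism $\CellCob\to\T$ factors through $\T^\nd$. Conversely, every symmetric monoidal functor $\CellCob\to\T^\nd$ over $\R$ preserves lifts of forward morphisms, so it is a morphism of trace theories. By \eqref{eq:free} we conclude that
\[\map(\CellCob,\T)\simeq\map_{/b}(E_0,E)\simeq\Tr_{\T^\nd}(c_0)=\ND_\infty(\T).\qedhere\]
\end{proof}

\section{Canonical extensions and natural operations}
So far we have characterised $\Cob_n$ among trace theories. We now pass to arbitrary targets, proving first Theorem \ref{thm:B} and then Theorem \ref{thm:A}.

\subsection{Proof of Theorem \ref{thm:B}}
Give $\Fun(\B,\cat)$ the Day convolution, so that its commutative algebras are the lax symmetric monoidal functors. One of them is $U=\bB(\emptyset,-)$, with $U(S)=\C_{S/}$. A \emph{coefficient system} is a commutative $U$-algebra $D$. By Theorem \ref{thm:unfold}, this is the same as an essentially surjective symmetric monoidal functor $\bB\to\bV$.

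Each $D(S)$ is symmetric monoidal, and so is each functor $f_!:=D(f)$. Since $f$ is left adjoint to $\bar f$ in $\bB$, the functor $f^*:=D(\bar f)$ is right adjoint to $f_!$. The cocartesian unstraightening $\Un(D)\to\B$ is a trace theory, with $jS=(S,\one_S)$ and
\[\Tr(f\colon Y\to W)\simeq\map_{D(Y)}(f^*\one_W,\one_Y).\]

\begin{proposition}\label{prop:extend}
Every reduced trace theory $\T$ has an associated coefficient system $D_\T$ with the following properties.
\begin{enumerate}
\item $\map(D_\T,D)\simeq\map(\T,\Un(D))$, naturally in the coefficient system $D$.
\item The objects of $D_\T(S)$ are spaces under $S$. A morphism is a cospan $Z\to W\ot Z'$ under $S$ with a trace on $Z'\to W$, and $U(S)\to D_\T(S)$ is the inclusion of the forward morphisms.
\item $D_\T(\emptyset)\simeq\T$ as symmetric monoidal categories under $\C$.
\end{enumerate}
\end{proposition}
\begin{proof}
The free cocartesian fibration on $\T\to\B$ is classified by $\Fr(S)=\T\times_\B\B_{/S}$ \cite{GHN}. This construction preserves products, so $\Fr$ is also the free commutative algebra on the symmetric monoidal functor $\T\to\B$. Put $\cE=U\otimes\Fr$. Then maps of coefficient systems $\cE\to D$ correspond to symmetric monoidal functors $s\colon\T\to\Un(D)$ over $\B$.

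By \cite{GHN}, $\Fr$ is the oplax colimit of the functors $\B(X,-)$ over the objects $jX$ of $\T$. The functor $U\otimes-$ preserves oplax colimits. As $X$ is dualizable, $U\otimes\B(X,-)\simeq U(X^\vee\otimes-)\simeq\bB(X,-)$. Hence $\cE(S)\to\T$ is the cartesian unstraightening of $jX\mapsto\bB(X,S)$. Its objects are the cospans $\psi=(X\to Z\ot S)$. A morphism $\psi\to\psi'$ is a morphism $t\colon jX\to jX'$ together with a map of cospans $\psi\Rightarrow\psi'\circ p(t)$.

Following the definition of $\GrCob$ in \cite{Bia2}, call the cartesian lifts of the morphisms $j(u)$ \emph{idle}. They are stable under the functoriality in $S$ and under external products. So inverting them pointwise gives a coefficient system $D_\T$. The map $\cE\to D$ associated with $s$ sends an idle morphism $\psi'u\to\psi'$ to the image under $D(\psi')$ of the map $u_!s(jX)\to s(jX')$. Thus it inverts all idle morphisms exactly when every $s(j(u))$ is cocartesian. This proves (1).

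Call $\psi'$ \emph{local} if it has the form $Z'=Z'\ot S$. A morphism from $X\to Z\ot S$ to such a $\psi'$ consists of a morphism $jX\to jZ'$, with apex $W$ say, and a map $Z\to W$ under $X\sqcup S$. By \eqref{eq:fibre}, this is the same as a morphism $\one\to jZ'$ with apex $W$ and a map $Z\to W$ under $S$. This description does not involve $X$. So mapping into local objects inverts idle morphisms. Moreover, every object has an idle morphism to a local one. Therefore $D_\T(S)$ is the full subcategory of local objects, which proves (2).

The projection $\cE(\emptyset)\to\T$ is symmetric monoidal, being induced by the map from $U$ to the terminal algebra. Local objects are closed under $\otimes$, and they project by an equivalence to $\T$. This gives $D_\T(\emptyset)\simeq\T$, naturally in $\T$. For $\T=\C$ we have $D_\C\simeq U$ by (1), and $\C$ has no nontrivial automorphisms. So the equivalence is one under $\C$.
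\end{proof}

We also need to change the value of a coefficient system at $\emptyset$.

\begin{lemma}\label{lem:change}
Let $D$ be a commutative algebra in $\Fun(\B,\cat)$ or in $\Fun(\B,\PrL)$. Evaluation at $\emptyset$, from $D$-algebras to $D(\emptyset)$-algebras, has a left adjoint $\V\mapsto D\otimes_{D(\emptyset)}\V$, computed pointwise. In particular the value of this algebra at $\emptyset$ is $\V$.
\end{lemma}
\begin{proof}
Evaluation at $\emptyset$ has the symmetric monoidal left adjoint $\V\mapsto\V\otimes\B(\emptyset,-)$. Day convolution with this object is the pointwise tensor product with $\V$. The claim follows because pushouts of commutative algebras are relative tensor products.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Define $\bB\to\bCob_n$ to be the functor corresponding to $D_{\Cob_n}$ under Theorem \ref{thm:unfold}. It has the description given in the introduction, by Proposition \ref{prop:extend}(2) and (3).

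Given $H$, we may replace $\bV$ by the essential image of $H$. Put $D=\bV(\one,H(-))$. By Theorem \ref{thm:unfold} and Propositions \ref{prop:extend} and \ref{prop:exist}, the space of extensions of $H$ is
\[\map(D_{\Cob_n},D)\simeq\map(\Cob_n,\Un(D))\simeq\ND_n(\Un(D)).\]
Here $\Tr(c_0)=\map(\varepsilon\eta,\id_\one)$. Under $D(S^0)\simeq\bV(H(*),H(*))$, the objects $c_1^*\one$ and $\one_{S^0}$ become $\id$ and $\eta\varepsilon$. So a trace on $c_1$ is a $2$-morphism $\delta\colon\id\Rightarrow\eta\varepsilon$, and $\lambda_1\circ\delta$ and $\lambda_2\circ\delta$ are the two triangle composites. By Lemma \ref{lem:nondeg}, $\lambda$ is nondegenerate exactly when it is the counit of an adjunction $\varepsilon\dashv\eta$. This proves (1).

For (2), let $F\colon\Cob_n\to\V$ be symmetric monoidal. By Lemma \ref{lem:change}, the map of coefficient systems $D_{\Cob_n}\to D_{\Cob_n}\otimes_{\Cob_n}\V$ evaluates to $F$ at $\emptyset$.
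\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Let $\C=\Ss$ from now on. Given a category with a set of marked cocones, its \emph{completion} is the category of presheaves sending these cocones to limit cones. Completion is left adjoint to the inclusion of $\PrL$, with all colimit cocones marked. It is symmetric monoidal and preserves adjunctions between functors that respect the markings; see \cite[5.3.6.2]{HTT} and \cite[\S4.8.1]{HA}. The category $\widehat\V$ of Definition \ref{def:nFrob} is an example.

Let $\T$ be a reduced trace theory. By \eqref{eq:extendable}, the algebra $j(*)$ is extendable. Mark in $D_\T(S)$ the images of the small sifted colimit cocones of $U(S)=\Ss_{S/}$. The functoriality and external products of $U$ preserve sifted colimits, and $U\to D_\T$ is essentially surjective. So completion gives a commutative algebra $\widehat D_\T$ in $\Fun(\B,\PrL)$. For $\T=\Ss$ we denote it by $\widehat U$. Since $\Ss$ is the free sifted cocompletion of $\Fin$ \cite[5.5.8.15]{HTT}, we have $\widehat U(\emptyset)\simeq\Psh(\Fin)$ and $\widehat D_\T(\emptyset)\simeq\widehat\T$.

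\begin{lemma}\label{lem:monadic}
We have $\widehat D_\T(S)\simeq\Mod_{jS}(\widehat\T)$, and the canonical map $\widehat U\otimes_{\Psh(\Fin)}\widehat\T\to\widehat D_\T$ is an equivalence.
\end{lemma}
\begin{proof}
For $\pi\colon\emptyset\to S$, the adjunction $\pi_!\dashv\pi^*$ extends to the completions, where both functors preserve colimits. The projection formula can be checked on representables, where it reads $M\sqcup X\simeq M\sqcup_S(S\sqcup X)$.

Every space under $S$ is the realisation of its bar resolution by spaces of the form $S\sqcup X$, and this cocone is marked. So the image of $\pi_!$ generates under colimits, and $\pi^*$ is conservative. By the Barr--Beck theorem \cite[4.7.3.5, 4.8.5.21]{HA}, $\widehat D_\T(S)$ is the category of modules over $\pi^*\one=jS$.

This applies in particular to $\widehat U$. The second claim then follows from the base change formula for module categories \cite[4.8.4.6]{HA}.
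\end{proof}

An extendable $\Ei$-algebra $\cA$ in $\V$ makes $\widehat\V$ a $\Psh(\Fin)$-algebra. We define the coefficient system
\[D_\cA:=\widehat U\otimes_{\Psh(\Fin)}\widehat\V,\qquad\text{so that}\qquad D_\cA(S)\simeq\Mod_{\int_S\cA}(\widehat\V).\]
The functors $f_!$ and $f^*$ are extension and restriction of scalars.

\begin{lemma}\label{lem:algebra}
A map $\lambda\colon\cA\to\one$ is $n$-nondegenerate in $\Un(D_\cA)$ if and only if it makes $\cA$ an $n$-Frobenius algebra. If $\V$ is presentably symmetric monoidal, the dualizability conditions may be tested in $\V$.
\end{lemma}
\begin{proof}
The functor $\int_{(-)}\cA\colon\Ss\to\CAlg(\widehat\V)$ preserves colimits. For $f\colon Y\to W$, write $R\to R'$ for its image and put $R''=R'\otimes_RR'$. A trace $\tau$ on $f$ is an $R$-linear map $R'\to R$.

Such a trace is nondegenerate exactly when the pairing $R''\to R'\to R$ is perfect. Indeed, the composite of $\tau^\dagger\colon R'\to R''$ with the unit is a copairing. Conversely, a perfect pairing identifies $R'$ with $\Hom_R(R',R)$, which makes $\tau$ cartesian, and perfect pairings are stable under base change.

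Suppose that $\tau$ is nondegenerate. Then $\tau_1$ identifies $R''$ with $\Hom_{R'}(R'',R')$. This gives an equivalence $\Hom_{R''}(R',R'')\simeq R'$ sending $\tau^\dagger$ to $1$. So the pairing of $\tau^\dagger$ induces an equivalence $R'\to\Hom_{R''}(R',R'')$. Hence it is perfect if and only if $R'$ is dualizable over $R''$. Taking $f=c_k$, we see that $\delta_{k+1}$ is nondegenerate if and only if $\cA$ is dualizable over $\int_{S^k}\cA$.

If $\V$ is presentably symmetric monoidal, the same argument can be run in $\V$. The outcome is the same, because the criterion of Lemma \ref{lem:nondeg}(1) involves only module maps between the objects $\int_X\cA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (1) is Proposition \ref{prop:one} and Theorem \ref{thm:infty}, and part (2) is Proposition \ref{prop:exist}. Each $\Cob_n$ lies under $\Gr$, so it is an object of $\Frob$ by \eqref{eq:extendable}.

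For (3), put $\T=\Cob_n$ and let $(\V,\cA)\in\Frob$. Let $\mathcal F$ be the space of symmetric monoidal functors $F\colon\T\to\V$ under $\Fin$ that preserve the colimits $\int_X$. Any such functor to $\widehat\V$ lands in $\V$, because $\T$ is reduced. Therefore
\begin{align*}
\mathcal F&\simeq\map_{\Psh(\Fin)/}(\widehat\T,\widehat\V)\simeq\map_{\widehat U/}(\widehat D_\T,D_\cA)\\
&\simeq\map_{U/}(D_\T,D_\cA)\simeq\ND_n(\Un(D_\cA)).
\end{align*}
The second equivalence is given by Lemmas \ref{lem:change} and \ref{lem:monadic}. The third holds because a map under $U$ automatically sends marked cocones to colimits. The fourth is given by Propositions \ref{prop:extend} and \ref{prop:exist}.

The universal map $\T\to\Un(D_\T)$ sends $\lambda$ to the morphism $\lambda$ of $D_\T(\emptyset)\simeq\T$. So the composite equivalence sends $F$ to $F(\lambda)\in\V(\cA,\one)$. By Theorem \ref{thm:known}(1), the morphism space in $\Frob$ is the fibre of this map over the given Frobenius form. By Lemma \ref{lem:algebra}, that fibre is contractible if $\cA$ is $n$-Frobenius and empty otherwise. Considering the identity functor shows that $\Cob_n$ is itself $n$-Frobenius.
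\end{proof}

\begin{remark}
The $n$-Frobenius conditions become strictly stronger as $n$ grows. If $\Cob_n$ were $(n+1)$-Frobenius, there would be a morphism $\Cob_{n+1}\to\Cob_n$ in $\Frob$. By uniqueness it would lie over $\B$, so $c_{n+1}$ would carry a trace in $\Cob_n$. This contradicts Theorem \ref{thm:A}(2), since $H_{n+1}(D^{n+1},S^n)\neq0$.
\end{remark}

\subsection{Natural operations and string topology}
\begin{proof}[Proof of Corollary \ref{cor:A}]
The space of natural operations is the limit of $\V(\int_X\cA,\int_Y\cA)$ over all extendable $\infty$-Frobenius algebras. By Theorem \ref{thm:A}, it is the value at the initial object $\CellCob$. In the same way, the natural units are the invertible elements of the commutative monoid $\CellCob(\emptyset,W)$.

This monoid maps to the monoid of spaces under $W$, with the coproduct as operation. There the only invertible element is the initial object $\id_W$, and its component is contractible. The fibre over it is $\Tr(\id_W)$. All elements of this fibre are nondegenerate, hence invertible. By \eqref{eq:traces} it is $\Omega^{\infty+1}\Wh(W)$.
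\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Restriction of local systems makes $S\mapsto\Fun(M^S,\Mod_R)$ a symmetric monoidal functor from $\Ss$ to the $(\infty,2)$-category $\PrL_R$ of presentable $R$-linear categories. The restriction functors have $R$-linear left adjoints, which satisfy base change for pushouts in $\Ss$. By the universal property of cospans \cite{Mac,CLL}, this functor extends to a symmetric monoidal functor $\bB\to(\PrL_R)^{\mathrm{co}}$. The associated coefficient system is $D(S)=\Fun(M^S,\Mod_R)^\op$, and $U(\emptyset)\to D(\emptyset)$ is $X\mapsto R\otimes\Sigma^\infty_+M^X$.

Put $L=\Sigma^dR$. The fundamental class is a morphism $\lambda\colon c_0^*\one\to L$ in $D(\emptyset)$. Let $\Delta\colon M\to M^2$ be the diagonal and $q\colon M^2\to M$ the first projection, and denote left Kan extension by $\sharp$. Poincar\'e duality with local coefficients, applied fibrewise over $M$, says that the cap product
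\[\map(\one_{M^2},\,L\otimes\Delta_\sharp\one)\longrightarrow\map(\one_M,\,q_\sharp\Delta_\sharp\one)=\map(\one_M,\one_M)\]
is an equivalence. The preimage of the identity is a morphism $\delta\colon c_1^*\one\to L^{-1}$ in $D(S^0)$, and it satisfies $\lambda_1\circ\delta\simeq\id$.

Now form $D\otimes_{D(\emptyset)}\V^\op$ along $\gamma^\op$, as in Lemma \ref{lem:change}. In this coefficient system $L$ is trivialised, so $\lambda$ is a nondegenerate trace by Lemma \ref{lem:nondeg}. Theorem \ref{thm:B} and Proposition \ref{prop:one} give the required functor $\GrCob\to\V^\op$.
\end{proof}

\end{document}
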